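\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newcommand{\dbar}{\overline\partial}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\title[Concavity and $L^2$ extension on complete K\"ahler manifolds]{A concavity theorem and the sharp Ohsawa--Takegoshi theorem on complete K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We strengthen the Nguyen--Wang monotonicity theorem for minimal $L^2$ extensions in two ways. On quasi-complete K\"ahler manifolds we replace monotonicity by concavity, under a weaker curvature assumption. On complete K\"ahler manifolds we remove the hypothesis that an $L^2$ extension already exists, and bound the minimal extension by the Ohsawa norm with the optimal constant. The weights may have arbitrary singularities, and the forms may have any bidegree $(n,q)$. In particular, the Ohsawa--Takegoshi theorem holds on bounded complete K\"ahler domains. This answers a question posed by Ohsawa in 1995.
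\end{abstract}

\maketitle

\section{Introduction}

In \cite[Chapter 3]{N} (see also \cite{NW}), Nguyen and Wang carried the Berndtsson--Lempert method \cite{BL} over to quasi-complete K\"ahler manifolds. Their main theorem says that the suitably normalized norm of a minimal extension is monotone along a family of weights. This yields the sharp constant of B{\l}ocki and Guan--Zhou \cite{Bl,GZ1} in the Ohsawa--Takegoshi theorem \cite{OT}, provided that some global $L^2$ extension is known to exist.

Existence is known on weakly pseudoconvex K\"ahler manifolds, with the optimal estimate, by Zhou--Zhu \cite{ZZ}. For cohomology classes it is known on holomorphically convex K\"ahler manifolds, by Qing--Zhou--Zhu \cite{QZZ}. These proofs work on the sublevel sets of a plurisubharmonic (psh) exhaustion. Ohsawa \cite{O} asked whether the extension theorem remains true on bounded domains which merely carry a complete K\"ahler metric. To our knowledge, the only case settled so far is extension from a single point, due to Chen--Wu--Wang \cite{CWW} and generalized by Xieping Wang; see \cite[Section 1]{W}. In this paper we improve the monotonicity theorem and prove existence on all complete K\"ahler manifolds.

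Our setting is as follows. Let $(X,\omega)$ be an $n$-dimensional K\"ahler manifold, and let $L$ be a holomorphic line bundle over $X$ with a singular metric $e^{-\phi}$, where $\phi$ is locally bounded above. Let $G\le 0$ be a function on $X$, let $\lambda>1$, put $\delta:=\lambda-1$, and assume that
\begin{equation}\label{hyp}
\Phi:=\phi+G\quad\text{and}\quad \Psi:=\phi+\lambda G\quad\text{are psh.}
\end{equation}
Psh weights are taken to be locally integrable, and identities between weights hold almost everywhere. We omit volume forms from integrals. For an $L$-valued $(n,q)$-form $F$ and $t\in\mathbb R$, put
\[
\|F\|_t^2:=\int_X|F|^2e^{-\phi-\lambda\max\{G-t,0\}}.
\]

Let $\mathcal A^q$ be the Fr\'echet space of $L$-valued $(n,q)$-forms $f$ with $f\in L^2_{\loc}(e^{-\phi})$ and $\dbar f\in L^2_{\loc}(e^{-\Phi})$. Let $\mathcal N^q$ be the closure in $\mathcal A^q$ of the subspace $\mathcal A^q\cap L^2_{\loc}(e^{-\Phi})$. An \emph{extension} of $f\in\mathcal A^q$ is a $\dbar$-closed form $F$ with $F-f\in\mathcal N^q$.

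For $q=0$ this is the usual notion. A section of $\mathcal O(K_X+L)\otimes\mathcal I(\phi)/\mathcal I(\phi+G)$ is represented by some $f\in\mathcal A^0$ through a partition of unity, and the above subspace is already closed, by Lemma \ref{interior}. For $q\ge1$ and quasi-psh $\phi$, it follows from \cite[Lemma 2.10]{QZZ} that $F$ and $f$ define the same class in the $q$th cohomology group of that sheaf, modulo the closure of zero. So they define exactly the same class when the group is Hausdorff, for instance when $X$ is holomorphically convex. We set
\[
I(t):=\inf\{\|F\|_t^2: F\text{ is an extension of }f\},\qquad
\|f\|_G^2:=\sup_{K\Subset X}\,\liminf_{t\to-\infty}\int_{K\cap\{t<G<t+1\}}|f|^2e^{-\Phi},
\]
with $\inf\emptyset=\infty$. Thus $\|f\|_G$ is the Ohsawa norm, taken with a lower limit.

\begin{theorem}[Main theorem]\label{main}
Assume \eqref{hyp}, and let $f\in\mathcal A^q$, where $0\le q\le n$.
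\begin{enumerate}
\item[(i)] If $(X,\omega)$ is quasi-complete and $I(0)<\infty$, then $r\mapsto I(\log r)$ is concave on $(0,\infty)$. In particular, $e^{-t}I(t)$ is decreasing. The same holds if, in the definition of $I$, we require $F-f\in L^2_{\loc}(e^{-\Phi})$.
\item[(ii)] If $X$ admits a complete K\"ahler metric and $\|f\|_G<\infty$, then $f$ has an extension of finite norm, and
\[
e^{-t}I(t)\le\frac{\lambda}{\lambda-1}\,\|f\|_G^2\qquad\text{for all }t\in\mathbb R.
\]
The constant is optimal.
\end{enumerate}
\end{theorem}

The main theorem of \cite[Chapter 3]{N} is the monotonicity in (i), under the additional assumption that $\phi$ is psh. Its parameter $\alpha>0$ is normalized to $1$ here, by replacing $(G,\lambda,t)$ with $(\alpha G,\lambda/\alpha,\alpha t)$. For psh $G$ and integrals over $\{G<t\}$, which correspond to $\lambda=\infty$, concavity was discovered by Guan \cite{G}; see \cite{GMY} for weakly pseudoconvex manifolds. Part (ii) is a special case of the following theorem.

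\begin{theorem}\label{ext}
Assume \eqref{hyp}, and that $X$ admits a complete K\"ahler metric. Let $c$ be a continuous integrable function on $(-\infty,0]$ such that $\inf e^{-s}c(s)>0$ and
\[
a(s):=\frac{c(0)}{\delta}+\int_s^0c(x)\,dx
\]
is log-concave; the last condition holds if $c$ is increasing. Then every $f\in\mathcal A^q$ with $\|f\|_G<\infty$ has an extension $F$ with
\[
\int_X|F|^2c(G)e^{-\phi-G}\le a(-\infty)\,\|f\|_G^2 .
\]
\end{theorem}

This is the estimate obtained in \cite{ZZ,QZZ}, for a somewhat larger class of functions $c$, under the convexity assumptions recalled above. Every weakly pseudoconvex K\"ahler manifold admits a complete K\"ahler metric \cite[Chapter VIII]{D2}. For domains we obtain:

\begin{theorem}\label{dom}
Let $D\subset\mathbb C^k$ be a balanced pseudoconvex domain, and let $\sigma$ be a psh function on $D$ with $\sigma(e^{i\theta}w)=\sigma(w)$ for all $\theta\in\mathbb R$. Let $\Omega\subset\mathbb C^{n-k}\times D$ be a domain which admits a complete K\"ahler metric. Write $z=(z',z'')$ and $\Omega':=\{z':(z',0)\in\Omega\}$. Then for every psh function $\varphi$ on $\Omega$ and every $f\in\mathcal O(\Omega')$ there is $F\in\mathcal O(\Omega)$ with $F(z',0)=f(z')$ and
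\[
\int_\Omega|F|^2e^{-\varphi(z)-\sigma(z'')}\le\int_De^{-\sigma}\int_{\Omega'}|f|^2e^{-\varphi(z',0)},
\]
provided that the two integrals on the right are finite.
\end{theorem}

When $D$ is a ball and $\sigma=0$, this answers Ohsawa's question, with the same optimal constant as in the pseudoconvex case. It also contains the main theorem of \cite[Chapter 4]{N}, where $\Omega$ is pseudoconvex and $\sigma$ is toric.

Let us describe the proof of Theorem \ref{ext}. Without a psh exhaustion we must multiply $f$ by a cut-off function. The resulting error has to be controlled uniformly while the twisting factor of the Ohsawa--Takegoshi method blows up. We take as the error the \emph{minimal} solution of a $\dbar$-equation one degree higher, and show that it obeys the same twisted estimate as the main term (Proposition \ref{two}). The error is then almost harmonic where the cut-off equals $1$. An interior estimate for singular weights (Lemma \ref{reverse}) shows that the limit still extends $f$.

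Several ingredients come from earlier work. The twisted inequality goes back to \cite{OT}, and the differential equations for the twisting factors to \cite{Bl,GZ1}. Twisted estimates for minimal solutions appear in \cite{BC,C,Bl}. Correcting a cut-off in the next degree is an idea of Demailly \cite{D1}, also used in \cite{W}. The separate regularization of two psh weights follows \cite[Chapter 2]{N}.

\section{A Bochner--Kodaira inequality with singular weights}

In this section $(X,\omega)$ is any K\"ahler manifold, and \eqref{hyp} holds.

\begin{definition}
A \emph{profile} is a quadruple $(v,a,b,c)$ of functions on $\mathbb R$ with the following properties. The function $v$ is smooth, increasing, zero near $-\infty$ and constant near $+\infty$. The functions $a,b,c$ are positive and continuous, and
\[
a'=-cv,\qquad b'=-av,\qquad bc\le a^2,\qquad av\le\delta b.
\]
Finally, $\eta:=b/a$ and $\mu:=a/c$ lie between two positive constants. Note that $\eta\le\mu$.
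\end{definition}

Fix a profile. We write $v,v',\eta,\dots$ also for their compositions with $G$. Put $m:=a(G)e^{-\Phi}$. Since $G\le0$,
\begin{equation}\label{comp}
a(0)e^{-\Phi}\le m\le a(-\infty)e^{-\Phi}.
\end{equation}
Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(m)$. The maximal operator $\dbar$ on $L^2(m)$ is closed. It is densely defined, because its domain contains all products of local test forms with local sections of $\mathcal I(\Phi)$. Let $\dbar^*$ be its adjoint. Let $*$ be the complex-linear Hodge operator, which maps $(n,p)$-forms isometrically to $(n-p,0)$-forms.

Denote by $\mathcal D^p$ the space of $L$-valued $(n,p)$-forms $\zeta$ with $\zeta,\dbar\zeta\in L^2(e^{-\phi})$. As $v$ vanishes near $-\infty$, both $v\zeta$ and $v\dbar\zeta$ lie in $L^2(m)$. For $\beta\in\Dom\dbar^*$ of type $(n,p+1)$, put
\[
N(\zeta):=\int_Xv'|\zeta|^2m,\qquad T_\zeta(\beta):=\langle v\zeta,\dbar^*\beta\rangle-\langle v\dbar\zeta,\beta\rangle .
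\]
Formally $T_\zeta(\beta)=\langle\dbar v\wedge\zeta,\beta\rangle$, but the definition involves no derivative of $G$.

\begin{lemma}\label{BK}
Let $\zeta\in\mathcal D^p$, and let $\beta\in\Dom\dbar\cap\Dom\dbar^*$ be an $(n,p+1)$-form with compact support. Then $\eta\beta\in\Dom\dbar^*$ and $\dbar{*\beta}\in L^2(m)$. With $\xi:=\dbar^*\beta$ and $\hat\xi:=\dbar^*(\eta\beta)$, we have
\begin{multline}\label{basic}
\max\big\{\|\eta^{1/2}\xi\|^2,\|\mu^{-1/2}\hat\xi\|^2\big\}+\|\eta^{1/2}\dbar{*\beta}\|^2+2|T_\zeta(\beta)|\\
\le N(\zeta)+2\Re\langle\hat\xi,\xi\rangle+\|\eta^{1/2}\dbar\beta\|^2 .
\end{multline}
\end{lemma}

\begin{proof}
\emph{Step 1: Smooth weights.} Suppose that $\Phi$ and $\Psi$ are smooth, with curvature at least $-\ell\omega$ for a continuous function $\ell\ge0$. Here $G=(\Psi-\Phi)/\delta$ may have any sign. We prove \eqref{basic} with the extra term $e:=(p+1)\int\ell\eta|\beta|^2m$ on the right. By Friedrichs' lemma we may take $\beta$ smooth.

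The $C^2$ metric $\eta m=b(G)e^{-\Phi}$ has curvature
\[
\Big(1-\frac v{\delta\eta}\Big)i\partial\dbar\Phi+\frac v{\delta\eta}\,i\partial\dbar\Psi+\Big(\frac v\eta\Big)'i\partial G\wedge\dbar G\ \ge\ -\ell\omega+\Big(\frac v\eta\Big)'i\partial G\wedge\dbar G ,
\]
and the adjoint of $\dbar$ for this metric sends $\beta$ to $\hat\xi/\eta$. Put $\gamma:=(\dbar G\wedge\cdot)^*\beta$ and $k:=1-\eta/\mu\ge0$. Then $\eta'=-kv$, so
\[
\eta\,(v/\eta)'=v'+kv^2/\eta,\qquad \hat\xi=\eta\xi+kv\gamma .
\]
The Bochner--Kodaira--Nakano identity \cite[Chapter VII]{D2} for $\eta m$ now gives
\[
\|\eta^{1/2}\dbar{*\beta}\|^2+\int v'|\gamma|^2m\le\int\frac{|\hat\xi|^2-kv^2|\gamma|^2}{\eta}\,m+\|\eta^{1/2}\dbar\beta\|^2+e .
\]
Expanding the square, we find pointwise that
\[
\frac{|\hat\xi|^2-kv^2|\gamma|^2}{\eta}=2\Re(\hat\xi,\xi)-E,\qquad E:=\eta|\xi|^2+\frac k\mu v^2|\gamma|^2 .
\]
By Cauchy--Schwarz, $|\hat\xi|^2\le(\eta+k\mu)E=\mu E$. Finally, $T_\zeta(\beta)=\int v'(\zeta,\gamma)m$, so $2|T_\zeta(\beta)|\le N(\zeta)+\int v'|\gamma|^2m$. These relations prove the claim.

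\emph{Step 2: Approximation of the weights.} Fix a smooth metric on $L$, so that weights become functions. By \cite[Th\'eor\`eme 9.1]{D1}, a psh weight on a K\"ahler manifold is the decreasing limit of smooth weights with curvature at least $-\ell_\nu\omega$, where the $\ell_\nu$ are continuous and decrease to $0$ almost everywhere. Take such sequences $\Phi_\nu$ and $\Psi_\nu$, with common $\ell_\nu$, and put $G_\nu:=(\Psi_\nu-\Phi_\nu)/\delta$.

Choose a real $\theta\in C_c^\infty(X)$ equal to $1$ near the support of $\beta$, and let $K:=\operatorname{supp}\theta$. Choose $t$ with $v=0$ on $(-\infty,t]$. For fixed $\nu$, the functions $(\Psi_l-\Phi_\nu)/\delta$ decrease, as $l\to\infty$, to a function which is at most $G$. After replacing $(\Psi_\nu)$ by a subsequence, we may therefore assume that
\begin{equation}\label{diag}
\int_{K\cap\{G\le t-1\}\cap\{G_\nu>t\}}\big(|\zeta|^2+|\dbar\zeta|^2\big)e^{-\Phi_\nu}\le1/\nu .
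\end{equation}
Since $0\le-a'/a=v/\mu\le\delta$, the function $a((y-x)/\delta)e^{-x}$ decreases in both $x$ and $y$. Hence $m_\nu:=a(G_\nu)e^{-\Phi_\nu}$ increases to $m$ almost everywhere.

Say that $x_\nu\in L^2(m_\nu)$ converges strongly, or weakly, to $x\in L^2(m)$ if $m_\nu^{1/2}x_\nu$ converges to $m^{1/2}x$ in that sense in unweighted $L^2$. A constant sequence $x\in L^2(m)$ converges strongly to $x$. Weak convergence implies convergence as currents, because $m_\nu\ge m_1$. Both kinds of convergence are preserved under multiplication by uniformly bounded functions which converge almost everywhere.

On $\{G>t-1\}$ we have $m_\nu\le Ce^{-\phi}$. By \eqref{diag} and dominated convergence, the forms $v(G_\nu)\zeta$, $v(G_\nu)\dbar\zeta$ and $v'(G_\nu)^{1/2}\zeta$ converge strongly on $K$ to the corresponding forms for $G$.

\emph{Step 3: Approximation of $\beta$.} In $L^2(m_\nu)\oplus L^2(m_\nu)$, project orthogonally onto the graph of $\dbar$:
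\[
(-\xi,\beta)=(y_\nu,\dbar y_\nu)+(-\dbar_\nu^*\beta_\nu',\beta_\nu').
\]
The pairs $(y_\nu,\dbar y_\nu)$ are bounded in norm, so a subsequence converges weakly to a pair $(y,\dbar y)$ in $L^2(m)\oplus L^2(m)$. Along this subsequence,
\[
\|y_\nu\|_\nu^2+\|\dbar y_\nu\|_\nu^2=\langle\dbar y_\nu,\beta\rangle_\nu-\langle y_\nu,\xi\rangle_\nu\longrightarrow\langle\dbar y,\beta\rangle-\langle y,\xi\rangle=0 .
\]
Also $\dbar\beta_\nu'=\dbar\beta$. So if $\beta_\nu:=\theta\beta_\nu'$, then $\beta_\nu$, $\dbar\beta_\nu$ and $\dbar_\nu^*\beta_\nu$ converge strongly to $\beta$, $\dbar\beta$ and $\xi$.

Apply Step 1 to $\beta_\nu$, with all integrals taken over $K$. The extra term tends to $0$, since $\beta_\nu$ converges strongly and $\ell_\nu\to0$ boundedly almost everywhere on $K$. The inequality shows that $\hat\xi_\nu:=\dbar^*_\nu(\eta(G_\nu)\beta_\nu)$ is bounded in norm, and then that $\dbar{*\beta_\nu}$ is. Pass to weak limits. The second limit is $\dbar{*\beta}$. The first is $\dbar^*(\eta\beta)$, as we see by letting $\nu\to\infty$ in
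\[
\langle y,\hat\xi_\nu\rangle_\nu=\langle\dbar y,\eta(G_\nu)\beta_\nu\rangle_\nu,\qquad y,\dbar y\in L^2(m).
\]
Now \eqref{basic} follows from the weak lower semicontinuity of norms.
\end{proof}

\section{A concavity theorem: Proof of Theorem \ref{main} (i)}

Recall from \cite[Chapter 2, Definition 4.1]{N} that $(X,\omega)$ is \emph{quasi-complete} if there are open sets $X_j$ increasing to $X$, K\"ahler forms $\omega_j\ge\omega$ on $X_j$, and functions $\chi_j\in C_c^\infty(X_j,[0,1])$ with the following properties. On each compact set, $\omega_j\to\omega$ uniformly and $\chi_j=1$ for large $j$. Moreover, $\epsilon_j:=\sup|\dbar\chi_j|_{\omega_j}\to0$. We also recall that the $L^2$ norm of an $(n,q)$-form decreases when the K\"ahler form increases \cite[Section 3]{D1}.

We need the following variant of the H\"ormander type of theorem in \cite[Chapter 2]{N}.

\begin{lemma}\label{horm}
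Let $(X,\omega)$ be quasi-complete, and take a profile with $a=b=c$. For every closed $\zeta\in\mathcal D^q$ there is a closed $h\in L^2(m)$ with $\|v\zeta-h\|^2\le N(\zeta)$.
\end{lemma}

\begin{proof}
Let $N:=N(\zeta)$, computed with $\omega$, and work on $(X_j,\omega_j)$. Since $\eta=\mu=1$, Lemma \ref{BK} and homogeneity give $|T_\zeta(\beta)|^2\le N(\|\dbar^*\beta\|^2+\|\dbar\beta\|^2)$ for compactly supported $\beta$. Applying this to $\chi_j\beta$, where $\beta\in\Dom\dbar^*$ is closed, we get
\[
|\langle\chi_jv\zeta,\dbar^*\beta\rangle|\le N^{1/2}\|\dbar^*\beta\|+C\epsilon_j\|\beta\|,
\]
with $C$ independent of $j$. By projecting onto $\ker\dbar$, we see that this holds for all $\beta\in\Dom\dbar^*$. The Hahn--Banach theorem gives $u_j$ with $\|u_j\|^2\le N$ and $\|\dbar(\chi_jv\zeta-u_j)\|\le C\epsilon_j$. Let $u$ be a weak limit point of $(u_j)$ in $L^2_{\loc}(m)$, and put $h:=v\zeta-u$.
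\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (i)]
The norms $\|\cdot\|_t$ are all equivalent to that of $L^2(e^{-\phi})$. In either definition of $I$, the competing forms of finite norm make up an affine space $F_0+S$, where $S$ consists of closed forms and contains every closed form in $L^2(e^{-\Phi})$. We may replace $S$ by its closure.

Fix $\epsilon>0$ and a smooth convex function $\psi$ with $\psi(s)=\max\{s,0\}$ for $|s|\ge\epsilon$. Define $I_\epsilon(t)$ like $I(t)$, but with the weight $W_t:=e^{-\phi-\lambda\psi(G-t)}$. Then $I$ and $I_\epsilon$ are continuous, and $e^{-\lambda\epsilon}I\le I_\epsilon\le I$.

Fix $t_0$. In the rest of the proof, norms and inner products refer to $W_{t_0}$, and $\psi,\psi',\psi''$ are evaluated at $G-t_0$. Let $F\in F_0+S$ be the minimizer, so that $F\perp S$. Let $h$ be the orthogonal projection of $\psi'F$ onto $S$.

Apply Lemma \ref{horm} to $F$, with $v=\delta\psi'$ and $a=b=c=e^{-\delta\psi}$. We have $W_{t_0}=e^{G-\psi}m$. Hence $W_{t_0}\le e^{t_0}m$ everywhere, and $e^{t_0}m\le e^\epsilon W_{t_0}$ where $\psi''\ne0$. The closed form given by the lemma lies in $S$, so
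\begin{equation}\label{dist}
e^{-\epsilon}\delta\,\big(\|\psi'F\|^2-\|h\|^2\big)\le\langle\psi''F,F\rangle .
\end{equation}
The smooth function $J(t):=\int_X|F-\lambda(t-t_0)h|^2W_t$ majorizes $I_\epsilon$ and agrees with it at $t_0$. Differentiation gives
\[
J'(t_0)=\lambda\langle\psi'F,F\rangle,\qquad
J''(t_0)=\lambda^2\|\psi'F\|^2-\lambda\langle\psi''F,F\rangle-2\lambda^2\|h\|^2 .
\]
Put $\alpha_\epsilon:=\lambda-e^{-\epsilon}\delta$. By \eqref{dist} and $0\le\psi'\le1$,
\[
J''(t_0)\le\lambda\alpha_\epsilon\|\psi'F\|^2\le\alpha_\epsilon J'(t_0).
\]
So, in the variable $r=e^{\alpha_\epsilon t}$, the continuous function $I_\epsilon$ is touched from above at every point by a smooth function whose second derivative there is nonpositive. It is therefore concave in $r$. As $\epsilon\to0$ we have $\alpha_\epsilon\to1$, so $I(\log r)$ is concave. Since it is also nonnegative, $I(\log r)/r$ is decreasing.
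\end{proof}

\section{The extension theorem: Proofs of Theorems \ref{ext} and \ref{main} (ii)}

\subsection{Minimal solutions in two consecutive degrees}
When $\omega$ is complete, we fix functions $\chi_j\in C_c^\infty(X,[0,1])$ with $\sup|\dbar\chi_j|\to0$, which equal $1$ on any given compact set for large $j$. In the next proposition $\zeta$ need not be closed.

\begin{proposition}\label{two}
Let $\omega$ be complete, fix a profile, and let $\zeta\in\mathcal D^q$. Then there are forms $u,u'\in L^2(m)$, both orthogonal to $\ker\dbar$, such that
\begin{equation}\label{chain}
\dbar(v\zeta-u)=v\dbar\zeta-u'
\end{equation}
and
\begin{equation}\label{est}
\int_X|u|^2c(G)e^{-\Phi}\le N(\zeta),\qquad \int_X|u'|^2c(G)e^{-\Phi}\le N(\dbar\zeta).
\end{equation}
\end{proposition}

\begin{proof}
Let $\beta\in\Dom\dbar^*$ be a closed $(n,q+1)$-form, and apply Lemma \ref{BK} to $\chi_j\beta$. We have $\dbar^*(\chi_j\beta)\to\xi:=\dbar^*\beta$ and $\dbar(\chi_j\beta)\to0$. Thus $\dbar^*(\eta\chi_j\beta)$ is bounded. So $\eta\beta\in\Dom\dbar^*$, and $\hat\xi:=\dbar^*(\eta\beta)$ satisfies
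\begin{equation}\label{closed}
\max\big\{\|\eta^{1/2}\xi\|^2,\|\mu^{-1/2}\hat\xi\|^2\big\}+2|T_\zeta(\beta)|\le N(\zeta)+2\Re\langle\hat\xi,\xi\rangle .
\end{equation}
As $\beta$ varies, $\xi$ runs through the range of $\dbar^*$, which is dense in $R:=(\ker\dbar)^\perp$. Also $\hat\xi\in R$. Taking $\zeta=0$ in \eqref{closed}, we find
\[
\|\hat\xi\|\le C\|\xi\|,\qquad \|\xi\|^2\le C\Re\langle\hat\xi,\xi\rangle .
\]
Hence $\xi\mapsto\hat\xi$ is well defined and extends to a bounded operator $Q:R\to R$. By the Lax--Milgram theorem, $Q$ is invertible.

By \eqref{closed} and homogeneity, $|T_\zeta(\beta)|\le C\|\xi\|$. So there is $u\in R$ with $T_\zeta(\beta)=\langle u,\xi\rangle$. By continuity, \eqref{closed} gives
\[
\|\mu^{-1/2}Q\xi\|^2+2|\langle u,\xi\rangle|\le N(\zeta)+2\Re\langle Q\xi,\xi\rangle\qquad\text{for all }\xi\in R .
\]
The choice $\xi=Q^{-1}u$ yields $\|\mu^{-1/2}u\|^2\le N(\zeta)$. As $m/\mu=c(G)e^{-\Phi}$, this is the first estimate in \eqref{est}.

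Let $P$ be the orthogonal projection onto $\ker\dbar$. For any $\beta\in\Dom\dbar^*$ we have $P\beta\in\Dom\dbar^*$ and $\dbar^*P\beta=\dbar^*\beta$. The definition of $u$ therefore gives $\langle v\zeta-u,\dbar^*\beta\rangle=\langle v\dbar\zeta,P\beta\rangle$, that is,
\[
\dbar(v\zeta-u)=P(v\dbar\zeta).
\]
Now repeat the construction with $\dbar\zeta\in\mathcal D^{q+1}$ in place of $\zeta$. We obtain $u'\perp\ker\dbar$ which satisfies the second estimate in \eqref{est} and $\dbar(v\dbar\zeta-u')=0$. But then $v\dbar\zeta-u'=P(v\dbar\zeta)$, which proves \eqref{chain}.
\end{proof}

\subsection{An interior estimate}
In this subsection $B_r:=B(0,r)\subset\mathbb C^n$, and $\Phi$ is a psh function on a neighbourhood of $\overline B_2$.

\begin{lemma}\label{interior}
There are constants $C,M>0$ such that, whenever $x\in B_1$, $0<\rho\le1$ and $y$ is a function with $y,\dbar y\in L^2(B(x,\rho),e^{-\Phi})$,
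\[
\int_{B(x,\rho/2)}|y|^2e^{-\Phi}\le C\rho^2\int_{B(x,\rho)}|\dbar y|^2e^{-\Phi}+C\rho^{-M}\int_{B(x,\rho)}|y|^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $\Phi\le0$ on $B_2$. The sheaf $\mathcal I(\Phi)$ is coherent \cite{Na}, so near $\overline B_2$ it is generated by a finite tuple $g$ of holomorphic functions. The strong openness theorem \cite{GZ2} says that $\mathcal I(\Phi)=\bigcup_{\epsilon>0}\mathcal I((1+\epsilon)\Phi)$. Hence $\int_{B_2}|g|^2e^{-(1+\epsilon)\Phi}<\infty$ for some $\epsilon>0$.

We claim that there are $C$ and $k$, independent of $x$ and $\rho$, such that every section $h$ of $\mathcal I(\Phi)$ over $B(x,\rho)$ satisfies
\begin{equation}\label{div}
|h(z)|^2\le C\rho^{-k}|g(z)|^2\int_{B(x,\rho)}|h|^2,\qquad z\in B(x,\rho/2).
\end{equation}
By Hironaka's principalization theorem (see \cite{BM}), there is a proper modification $\pi$ of a neighbourhood of $\overline B_2$, with smooth source, such that the ideal $(g\circ\pi)$ is locally generated by a monomial $w^\gamma$. Cover the compact set $\pi^{-1}(\overline B_{3/2})$ by finitely many relatively compact subsets of such charts. For a uniform constant $c_1>0$, each $p\in\pi^{-1}(z)$ is the centre of a closed coordinate polydisc of radius $c_1\rho$ which $\pi$ maps into $B(z,\rho/4)$. On this polydisc, $h\circ\pi=w^\gamma H$ with $H$ holomorphic. The mean of $\log|w_i|$ over any circle of radius $c_1\rho$ is at least $\log(c_1\rho)$. So the submean inequality for $\log|H|$ gives
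\[
|H(p)|\le(c_1\rho)^{-|\gamma|}\sup_{B(z,\rho/4)}|h| .
\]
Since $|w^\gamma(p)|\le C|g(z)|$, the submean inequality for $|h|^2$ proves \eqref{div}.

H\"ormander's theorem on $B(x,\rho)$, with the weight $\Phi+|z-x|^2/\rho^2$, gives $y=h+y_1$, where $h$ is a section of $\mathcal I(\Phi)$ and
\[
\int_{B(x,\rho)}|y_1|^2e^{-\Phi}\le C\rho^2\int_{B(x,\rho)}|\dbar y|^2e^{-\Phi}.
\]
Let $E:=B(x,\rho/2)\cap\{e^{\epsilon\Phi}<\rho^k\}$. Then $\int_E|g|^2e^{-\Phi}\le C\rho^k$, and so by \eqref{div}
\[
\int_E|h|^2e^{-\Phi}\le C\int_{B(x,\rho)}|h|^2\le 2C\int_{B(x,\rho)}\big(|y|^2+|y_1|^2e^{-\Phi}\big).
\]
This bounds $\int_E|y|^2e^{-\Phi}$ as required. On $B(x,\rho/2)\setminus E$ we have $e^{-\Phi}\le\rho^{-k/\epsilon}$. The lemma follows with $M=k/\epsilon$.
\end{proof}

\begin{lemma}\label{reverse}
Let $y\in L^2(B_1,e^{-\Phi})$ be a vector of functions such that
\[
\int|\dbar(\theta y)|^2e^{-\Phi}\le C_0\int|\dbar\theta|^2|y|^2e^{-\Phi}\qquad\text{for all real }\theta\in C_c^\infty(B_1).
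\]
Then $\int_{B_{1/2}}|y|^2e^{-\Phi}\le C\int_{B_1}|y|^2$, where $C$ depends only on $\Phi$ and $C_0$.
\end{lemma}

\begin{proof}
For $k\ge1$, put $r_k:=1-2^{-k}$ and $Y_k:=\int_{B_{r_k}}|y|^2e^{-\Phi}$. Choose $\theta\in C_c^\infty(B_{r_{k+1}})$ with $\theta=1$ on $B_{r_k+2^{-k-2}}$ and $|\dbar\theta|\le C2^k$. Let $\rho:=\epsilon2^{-k}$, where $\epsilon\le1/4$. Cover $B_{r_k}$ by balls of radius $\rho/2$, with centres in $B_{r_k}$, whose doubles have overlap bounded in terms of $n$. Summing Lemma \ref{interior} over these balls and using the hypothesis, we get
\[
Y_k\le C_1\epsilon^2Y_{k+1}+C_1\epsilon^{-M}2^{Mk}\int_{B_1}|y|^2,
\]
with $C_1$ independent of $\epsilon$ and $k$. Fix $\epsilon$ with $C_1\epsilon^2\le2^{-M-1}$ and iterate. The resulting series converges, and the remainder tends to $0$ because $(Y_k)$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{ext}}
We first reduce to the case where $\omega$ is complete. If $\hat\omega$ is a complete K\"ahler form, then so is $\omega+\hat\omega/l$, and passing to it does not increase $\|f\|_G$. The extensions of $f$ form a closed affine subspace of $L^2_{\loc}(e^{-\phi})$, which does not depend on the metric. So a weak limit point, as $l\to\infty$, of the extensions obtained for $\omega+\hat\omega/l$ has the required properties. From now on $\omega$ is complete, and $A:=a(-\infty)$.

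\emph{Step 1: The profiles.} For $s>0$ put $c(s):=c(0)e^{-\delta s}$ and $a(s):=c(s)/\delta$. Then $a(s)=\int_s^\infty c$ on $\mathbb R$. By log-concavity, $a/c$ decreases to $1/\delta$. Hence $b(s):=\int_s^\infty a=\int_s^\infty(a/c)\,c$ satisfies $a/\delta\le b\le a^2/c$.

Let $K_j:=\operatorname{supp}\chi_j$. Choose $t_j<-j-1$ such that $U_j:=K_j\cap\{t_j<G<t_j+1\}$ satisfies
\[
\int_{U_j}|f|^2e^{-\Phi}\le\|f\|_G^2+1/j,\qquad\int_{U_j}|\dbar f|^2e^{-\Phi}\le1/j .
\]
Let $v_j$ be smooth, equal to $0$ on $(-\infty,t_j]$ and to $1$ on $[t_j+1,\infty)$, with $0\le v_j'\le1+1/j$. Put $\kappa_j(s):=\int_0^sv_j$. This function is convex, increasing and bounded below. It satisfies $\kappa_j(s)\ge s$, with equality for $s\ge t_j+1$. Therefore
\[
(v_j,a_j,b_j,c_j):=(v_j,\ a\circ\kappa_j,\ b\circ\kappa_j,\ c\circ\kappa_j)
\]
is a profile. With $m_j:=a_j(G)e^{-\Phi}$ and $c_0:=\inf_{s\le0}e^{-s}c(s)$, we have
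\begin{equation}\label{unif}
a(0)e^{-\Phi}\le m_j\le Ae^{-\Phi},\qquad c_j(G)e^{-\Phi}\ge c_0e^{-\phi}.
\end{equation}
The function $x-\log a_j((y-x)/\delta)$ is convex, and increasing in $x$ and in $y$. So the weight $-\log m_j$ is psh.

\emph{Step 2: The form $F$.} Apply Proposition \ref{two} to the $j$th profile and $\zeta_j:=\chi_jf\in\mathcal D^q$. This gives forms $u_j$ and $u_j'$. As $\dbar\zeta_j=\dbar\chi_j\wedge f+\chi_j\dbar f$ and $\sup|\dbar\chi_j|\to0$, we get
\[
\limsup_{j\to\infty}\int_X|u_j|^2c_j(G)e^{-\Phi}\le A\|f\|_G^2,\qquad\lim_{j\to\infty}\int_X|u'_j|^2c_j(G)e^{-\Phi}=0 .
\]
By \eqref{unif}, $u_j'\to0$ in $L^2(e^{-\phi})$, and a subsequence of $(u_j)$ converges weakly in $L^2(e^{-\phi})$ to a form $F$. On each set $\{G>-l\}$ we have $c_j(G)=c(G)$ for large $j$. So $F$ satisfies the estimate in the theorem.

\emph{Step 3: The sequence $(u_j')$ is bounded in $L^2_{\loc}(e^{-\Phi})$.} Work in a chart containing $\overline B_2$, over which $L$ is trivial. Let $j$ be so large that $\chi_j=1$ on $B_1$. Let $P_j$ be the orthogonal projection of $L^2(B_1,m_j)$ onto the closed forms, and put $h_j:=P_ju_j'$. By \eqref{chain}, $u_j'-v_j\dbar f$ is closed on $B_1$. Hence
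\[
u_j'-h_j=(1-P_j)(v_j\dbar f),
\]
which is bounded in $L^2(B_1,e^{-\Phi})$ by \eqref{unif}. In particular, $(h_j)$ is bounded in unweighted $L^2(B_1)$.

Let $\theta\in C_c^\infty(B_1)$ be real, and let $y\in\Dom\dbar$ on $B_1$. Since $u'_j$ is orthogonal to all closed forms in $L^2(X,m_j)$,
\[
\langle h_j,\dbar(\theta y)\rangle=\langle u_j',\dbar(\theta y)\rangle=0 .
\]
Thus $\theta h_j\in\Dom\dbar\cap\Dom\dbar^*$, with
\[
\dbar(\theta h_j)=\dbar\theta\wedge h_j,\qquad\dbar^*(\theta h_j)=-(\dbar\theta\wedge\cdot)^*h_j .
\]
Apply Lemma \ref{BK} on $(B_1,\omega)$, with $(\phi,G)$ replaced by $(-\log m_j,0)$, with the profile $(0,1,1,1)$, and with $\zeta=0$. It gives
\[
\int|\dbar(\theta\,{*h_j})|^2m_j\le2\int|\dbar\theta|^2|{*h_j}|^2m_j .
\]
The form $*h_j$ has type $(n-q-1,0)$, so $\dbar$ acts separately on its coefficients. By \eqref{unif}, the vector of these coefficients satisfies the hypothesis of Lemma \ref{reverse}, with $C_0$ independent of $j$. Hence $(h_j)$, and with it $(u_j')$, is bounded in $L^2(B_{1/2},e^{-\Phi})$.

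\emph{Step 4: $F$ is an extension of $f$.} By Steps 2 and 3, $u_j'\to0$ weakly in $L^2_{\loc}(e^{-\Phi})$. Put $y_j:=u_j-v_j\zeta_j$. Both $y_j$ and $\dbar y_j=u_j'-v_j\dbar\zeta_j$ lie in $L^2(e^{-\Phi})$, so $y_j\in\mathcal N^q$. Since $v_j(G)\to1$ almost everywhere,
\[
y_j\to F-f\ \text{ weakly in }L^2_{\loc}(e^{-\phi}),\qquad\dbar y_j\to-\dbar f\ \text{ weakly in }L^2_{\loc}(e^{-\Phi}).
\]
Hence $\dbar F=0$, and $y_j\to F-f$ weakly in $\mathcal A^q$. The closed subspace $\mathcal N^q$ is weakly closed, so $F-f\in\mathcal N^q$. \qed

\subsection{Proof of Theorem \ref{main} (ii)}
As $I$ is constant on $[0,\infty)$, we may assume that $t\le0$. Take $c(s):=e^{s-\lambda\max\{s-t,0\}}$. Then $c/a$ increases on $(-\infty,t]$ and equals $\delta$ on $[t,0]$, so $a$ is log-concave. Moreover, $a(-\infty)=e^t\lambda/(\lambda-1)$. Theorem \ref{ext} gives the estimate.

For optimality, take $X=\mathbb C$, $f=dz$, $\phi=\lambda\max\{\log|z|^2,0\}$ and $G=\min\{\log|z|^2,0\}$. Then $\|f\|_G^2=2\pi$. The weights are radial, so the minimal extension is $dz$. Thus $I(t)=2\pi e^t\lambda/(\lambda-1)$ for all $t\le0$. \qed

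\section{Ohsawa's question: Proof of Theorem \ref{dom}}

We apply Theorem \ref{ext} on the deformation of $\Omega$ to the normal bundle of $\Omega'$. For other uses of this deformation in extension problems, see \cite[Chapter 4]{N} and \cite{HTW}.

Let $M$ be the right-hand side of the inequality in the theorem. Fix an integer $l\ge1$, and put $R:=e^{1/\sqrt l}$. Consider the domain
\[
X:=\{(\tau,z',w):|\tau|<R,\ w\in D,\ (z',\tau w)\in\Omega\}\subset\mathbb C^{n+1}.
\]
It is biholomorphic to the closed submanifold $\{z''=\tau w\}$ of $\{|\tau|<R\}\times D\times\Omega$, so it admits a complete K\"ahler metric. Put
\[
\phi:=\max\{\varphi(z',\tau w)+\sigma(w),-l\},\qquad G:=\log|\tau/R|^2 .
\]
Then \eqref{hyp} holds for every $\lambda>1$, and $\mathcal I(\phi+G)$ is the ideal of the hypersurface $\{\tau=0\}=\Omega'\times D$. We identify functions with $(n+1,0)$-forms, and normalize norms by Lebesgue measure. Let $\tilde f\in\mathcal A^0$ be obtained by patching local holomorphic extensions of the function $f(z')$ on this hypersurface.

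Let $p$ be a bounded subharmonic function near $0\in\mathbb C$. By upper semicontinuity and the submean inequality, the mean of $|p-p(0)|$ over the circle $|\tau|=r$ tends to $0$ with $r$. Apply this to $\tau\mapsto\phi(\tau,z',w)$. Dominated convergence on compact subsets of $\Omega'\times D$ then gives
\[
\|\tilde f\|_G^2\le\pi R^2\int_{\Omega'\times D}|f(z')|^2e^{-\phi(0,z',w)}\le\pi R^2M .
\]
Use Theorem \ref{ext} with $c(s):=e^s+l^2e^{ls}$ and $\delta:=c(0)$, so that $a(-\infty)=l+2$. We obtain $H\in\mathcal O(X)$ with $H(0,z',w)=f(z')$ and
\begin{equation}\label{H}
\int_X|H|^2c(G)\,|\tau|^{-2}e^{-\phi}\le\pi(l+2)M .
\end{equation}

All the data are invariant under $(\tau,z',w)\mapsto(e^{i\theta}\tau,z',e^{-i\theta}w)$. After averaging, we may assume that $H$ is invariant too. For $z\in\Omega$, the function $\tau\mapsto H(\tau,z',z''/\tau)$ is holomorphic and rotation invariant on an annulus containing $\{1\le|\tau|<R\}$. It is therefore constant, equal to $F(z):=H(1,z',z'')$. When $z''=0$ the same holds on the whole disc, so $F(z',0)=f(z')$.

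For $|\tau|\ge1$ we have $\sigma(z''/\tau)\le\sigma(z'')$, because radial subharmonic functions are increasing. Also
\[
\int_{1<|\tau|<R}c(G)|\tau|^{-2}=\pi\int_{-2\log R}^0c(s)\,ds\ge\pi l\,(1-R^{-2l}).
\]
Restricting \eqref{H} to $1<|\tau|<R$ and substituting $w=z''/\tau$, we find
\[
\int_\Omega|F|^2e^{-\max\{\varphi(z)+\sigma(z''),-l\}}\le\frac{R^{2k}(l+2)}{l\,(1-R^{-2l})}\,M .
\]
The factor in front of $M$ tends to $1$ as $l\to\infty$. Montel's theorem and Fatou's lemma complete the proof. \qed

\begin{remark}
We do not know whether Theorem \ref{main} (ii) holds on every quasi-complete K\"ahler manifold. Our proof cuts off twice with respect to the same metric: once in forming $\zeta_j$, and again in Proposition \ref{two}, after $t_j$ has been chosen. Quasi-completeness provides only one cut-off function for each metric $\omega_j$.
\end{remark}

\end{document}
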